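\documentclass{article}
\usepackage[margin=1.25in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{cite,enumerate}
\usepackage[parfill]{parskip}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\RP}{\mathbb{RP}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Sq}{Sq}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\begin{document}
\title{Nontriviality of the $w_2w_3$ quantum cellular automaton}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that no finite-depth circuit diagonalizes the commuting projector Hamiltonian of the four-dimensional $w_2w_3$ phase, even with arbitrary finite-dimensional ancillas. Consequently, the quantum cellular automaton of Chen and Hsin is not a composition of circuits, shifts and reversible classical automata. The obstruction is a Kramers degeneracy which appears when the model is compactified on $\RP^3$.
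\end{abstract}

\tableofcontents

\section{Introduction}

A quantum cellular automaton (QCA) is an automorphism of the observables of a spin system which moves supports by a bounded distance. Finite-depth circuits and shifts are examples, and a QCA is called trivial if, after adding ancillas, it is a composition of these. For finite-dimensional spins in one and two dimensions there are no others \cite{GNVW,FH}. Haah, Fidkowski and Hastings found the first candidate for a nontrivial QCA, in three dimensions \cite{HFH}. Unconditional proofs of nontriviality came only recently, from Yang \cite{Yang} for the chiral $\Z_p$ automata and from Kwan, Long and Haah \cite{KLH} for the automaton of \cite{HFH}. Both concern three dimensions.

In higher dimensions the candidates come from the cobordism classification of invertible phases \cite{Kapustin,FreedHopkins}. Fidkowski, Haah and Hastings conjectured that the QCA associated with a Stiefel--Whitney action is nontrivial exactly when the action is nonzero on some closed orientable manifold \cite{FHH24}. Sun, Wang, Yang, Tantivasadakarn and Chen constructed such automata for all products of Stiefel--Whitney classes, and gave circuits for their representatives when the action vanishes on orientable manifolds \cite{Sun}. The first open case of the converse is the action $w_2w_3$ in four spatial dimensions. It describes the lowest-dimensional bosonic invertible phase which is neither chiral nor protected by a symmetry. Exactly solvable models were given in \cite{ChenHsin,FHH21}, and Chen and Hsin \cite{ChenHsin} found a QCA which disentangles their Hamiltonian. The argument for nontriviality in \cite{FHH21} assumes that there is no nontrivial invertible phase of fermions in three dimensions, which is not known.

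Here we prove that this QCA is nontrivial. More precisely, we show that a circuit can make all terms of the $w_2w_3$ Hamiltonian in a cube diagonal only if its range is at least proportional to the side of the cube (Theorem \ref{thm:main}). The gates are arbitrary, no symmetry or translation invariance is imposed, and the ancillas may have any finite dimensions. It follows that every QCA which diagonalizes this Hamiltonian is nontrivial, and stays so if reversible classical automata are also counted as trivial (Corollary \ref{cor:qca}).

The proof computes one trace in two ways. Put the model on a cyclic cover of a tube, branched along a surface, and take the trace of a deck involution $\tau$ over the ground space with free boundary conditions. In Euclidean language the time circle shrinks at the free boundary, while a spatial circle shrinks at the branch locus. Together with the twist by $\tau$, this makes the cross-section of spacetime an $\RP^3$, on which Hermitian conjugation acts as a reflection. The associated $\RP^3$-bundle over $\RP^2$ is a Milnor hypersurface with $w_2w_3\neq0$. As a result, the transfer matrix along the tube has the Kramers degeneracy of a Haldane chain \cite{PTBO}, and no Hermitian insertion at the ends of the tube can lift it. This is Section \ref{sec:trace}.

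If a circuit diagonalized the Hamiltonian, then away from the branch locus the same trace would count classical configurations, and a Perron--Frobenius argument would forbid the degeneracy. It could then come only from the branch locus, which carries a two-dimensional invertible state with the symmetry $\tau$. Such a state can produce Kramers degeneracy if its $\Z_2$ index is nontrivial \cite{COSY}. We exclude this by taking a four-fold cover, so that $\tau$ is a square. The $\Z_4$ index changes sign when the branch locus is turned around, and turning it around is a continuous process in flat space. Hence the $\Z_4$ index is even. This is Section \ref{sec:main}.

Note that the theorem concerns the Hamiltonian and not only its ground state. Whether a finite-depth circuit can prepare the ground state remains open. With infinite-dimensional ancillas the two classification problems coincide \cite{JST}, but our traces require finite dimensions.

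Lifting local data to covers and immersions goes back to \cite{Hastings}. Permutations of copies were used to construct invariants in \cite{Sopenko24,JST,Yang}, and our treatment of domain walls builds on \cite{ElseNayak,Sopenko21}; see also \cite{GRS}. The algebraic counterpart of the $w_2w_3$ obstruction is the Klein invariant of Johnson-Freyd and Reutter \cite{JFR}, whose argument also rests on the positivity of a trace.

\section{Framework}

\subsection{The Hamiltonian}

Chains and cochains have $\Z_2$ coefficients. Our complexes are cubical sets with normalized cochains, so that cubes may be collapsed along coordinate directions. We use the products $\cup_i$ of \cite{ChenTata}. All we need is that they are natural and represent the cup product and the Steenrod squares.

A \textbf{field} is a pair $F=(A,B)\in C^2\oplus C^3$, and a \textbf{gauge parameter} is a pair $g=(a,b)\in C^1\oplus C^2$. A field is flat if $\delta F=0$. For flat $F$ the action is the 5-cocycle
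\begin{equation}
\Omega(F)=A\cup B+B\cup_1B+A\cup(A\cup_1A),
\end{equation}
which represents $AB+\Sq^2B+A\Sq^1A$. We quantize it in the manner of Dijkgraaf and Witten \cite{DW}. On a 4-manifold $X$, for $g$ vanishing on $\partial X$, put
\begin{equation}
\Theta_X(F,g)=\int_{X\times[0,1]}\Omega(F+\delta\hat g),
\end{equation}
where $\hat g$ equals $g$ on $X\times\{1\}$ and vanishes on the rest of the boundary. Since $\Omega$ is closed and vanishes on fields pulled back from a 4-dimensional complex, Stokes' theorem shows that $\Theta$ does not depend on $\hat g$. It also gives
\begin{align}
\int_Q\Omega(F+\delta g)&=\int_Q\Omega(F)+\Theta_{\partial Q}(F,g),\label{eq:stokes}\\
\Theta(F,g+g')&=\Theta(F,g)+\Theta(F+\delta g,g'),\qquad \Theta(F,\delta k)=0,\label{eq:cocycle}
\end{align}
where $Q$ is a 5-manifold and $k$ vanishes on $\partial X$.

Place a qubit on every 2-cell and 3-cell of $X$, so that basis vectors are labelled by fields. Place an ancilla of any finite dimension, with a chosen basis, on every vertex. For a 1-cell or 2-cell $\sigma$, regarded as a gauge parameter, let
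\[
G_\sigma|F\rangle=(-1)^{\Theta(F,\sigma)}|F+\delta\sigma\rangle .
\]
This is defined when $F$ is flat on the 4-cubes containing $\sigma$, and involves only those cubes.

\begin{definition}
The \textbf{terms} of the $w_2w_3$ Hamiltonian are the projectors $\Pi_s$ onto fields which are flat on a 4-cube $s$, the projectors $\frac12(1+G_\sigma)\prod_{s\supset\sigma}\Pi_s$, and the projectors $|0\rangle\langle0|$ on the ancillas.
\end{definition}

The terms commute by \eqref{eq:cocycle}, and the Hamiltonian is minus their sum. A vector \textbf{satisfies} a term if it is fixed by it. Changing $\Omega$ by a natural coboundary conjugates the terms by a diagonal circuit, so the choice of cocycle is immaterial.

\begin{remark}\label{rem:CH}
On $\Z^4$ this is the model of \cite{ChenHsin} and \cite[Sec.~5]{Sun}. There the $G_\sigma$ are extended to commuting operators on all fields, in such a way that they generate the flatness terms, and a QCA is constructed which takes these operators to single-site Pauli $Z$'s. That QCA takes every term to a diagonal operator.
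\end{remark}

A \textbf{circuit of range} $\ell$ is a product of layers of unitary gates, with disjoint supports in each layer, such that the maximal gate diameters of the layers add up to at most $\ell$.

\subsection{Ground spaces}

For a subcomplex $\Lambda$ which is a compact 4-manifold, let $P_\Lambda$ be the product of the terms attached to the 4-cubes of $\Lambda$ and to the cells $\sigma$ of $\Lambda$ not contained in $\partial\Lambda$. It acts on the qubits of $\Lambda$.

\begin{lemma}\label{lem:dim}
If $\Lambda\cong D^3\times S^1$, then $\Tr P_\Lambda=|C^2(\partial\Lambda)|$.
\end{lemma}
\begin{proof}
On flat fields $P_\Lambda$ is the average over $g\in C^1(\Lambda,\partial\Lambda)\oplus C^2(\Lambda,\partial\Lambda)$, and only closed $g$ contribute to the trace. Since $H^1(\Lambda,\partial\Lambda)=H^2(\Lambda,\partial\Lambda)=0$, these are exact and contribute no sign, and there are $|C^1(\Lambda,\partial\Lambda)|$ of them. Since $H^3(\Lambda)=0$, there are $|C^2(\Lambda)|$ flat fields. The trace is therefore $|C^2(\Lambda)|/|C^2(\Lambda,\partial\Lambda)|$.
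\end{proof}

We also need the invertibility of the model on the covers introduced below. The proof is in Appendix \ref{app:inv}.

\begin{prop}\label{prop:inv}
Let $X$ be a closed oriented cubulated 4-manifold. The Hamiltonian has a unique ground state $\psi$, and there are a pure state $\psi'$ of auxiliary qubits and a circuit $W$ with $\psi\otimes\psi'=W|0\rangle$. If $\eta$ satisfies the terms near a site, then $W^\dagger(\eta\otimes\psi')$ is in the state $|0\rangle$ at that site. The range of $W$ and the meaning of ``near'' depend only on the local geometry, and the gates of $W$ are obtained from local choices.
\end{prop}

In particular, if $Q$ is the product of the terms near the support of an operator $O$, then
\begin{equation}\label{eq:ltqo}
QOQ=\langle\psi|O|\psi\rangle\,Q .
\end{equation}

\subsection{Branched covers}

A \textbf{loop} is an oriented simple closed lattice path $\gamma$ in $\Z^3$. We require its straight segments, and the distances between non-adjacent segments, to be much longer than the radii used below. On $\R^4=\R^3\times\R$ let $u$ be the last coordinate, and let $r$ be the $L^\infty$ distance to the \textbf{axis} $\gamma\times\R$.

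Take a tube around the axis, pass to a cyclic $k$-fold cover branched along the axis, and unwrap it $n$ times along $\gamma$. The result is a cubical complex, which we view as a \textbf{ring} of $n$ identical \textbf{blocks}. The cuts between blocks lie over the middle of a straight segment. The orientation of $\gamma$ singles out a generator $h$ of the group $\Z_k$ permuting the sheets, and reversing $\gamma$ replaces $h$ by $h^{-1}$. Unless stated otherwise, $k=4$ and $\tau=h^2$.

Throughout, $\lambda$ denotes a positive constant independent of $n$, which may change from one occurrence to the next. Formulas involving $\lambda^n$ are exact for all $n\ge1$. Factors of 2 independent of $n$ will matter.

\section{Characters of periodic networks}

This section collects the linear algebra needed to discuss Kramers degeneracy without referring to a particular transfer matrix.

\subsection{Real and quaternionic characters}

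Let $E$ be a finite-dimensional complex vector space, whose elements we call \textbf{letters}. A linear map $M:E\to\End(V)$, with $V$ finite-dimensional, extends multiplicatively to $E^{\otimes n}$.

\begin{definition}
The \textbf{character} of $M$ is the function $\chi(x)=\Tr M(x)$ on $\bigoplus_{n\ge1}E^{\otimes n}$. It is \textbf{irreducible} if $V\ne0$ and the operators $M(x)$ span $\End(V)$.
\end{definition}

By the representation theory of algebras, irreducible characters are linearly independent, and every character is a finite sum of them. We call the summands its constituents.

Suppose that $E$ has an antilinear involution $*$, extended letter by letter. We call $\chi$ self-conjugate if $\chi(x^*)=\overline{\chi(x)}$. If $\chi$ is also irreducible, there is an antilinear $J$ on $V$ with $JM(x)=M(x^*)J$ and $J^2=\pm1$, and $\chi$ is called \textbf{real} or \textbf{quaternionic} accordingly. An arbitrary character is called real if it comes from some $M$ admitting such a $J$ with $J^2=1$. Taking a composition series over $\R$, one sees that \emph{quaternionic constituents of a real character have even multiplicity}.

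Characters arise by contracting a tensor network which is the same on each block of a ring. By an \textbf{MPO} we mean a family of operators
\[
\sum\Tr(M^{a_1}\cdots M^{a_n})\,e_{a_1}\otimes\cdots\otimes e_{a_n},
\]
where the $e_a$ act on one block and the matrices $M^a$ do not depend on $n$. It is real if the $e_a$ can be taken Hermitian and the $M^a$ real. We allow the matrices to depend linearly on one letter per block, and then require them to be real for letters with $x^*=x$. Partial traces and conjugation by a periodic circuit preserve real MPOs.

\begin{lemma}\label{lem:rank}
If a matrix satisfies $|\Tr M^n|=\lambda^n$ for all $n\geq1$, then it has exactly one nonzero eigenvalue, counted with multiplicity. In particular its large powers have rank one.
\end{lemma}
\begin{proof}
The nonzero eigenvalues $t_i$ satisfy $\sum_{i,j}(t_i\bar t_j)^n=\lambda^{2n}$, and distinct geometric sequences are linearly independent.
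\end{proof}

\subsection{Positivity}

In the next proposition the letter spaces $E_\pm$ are matrix algebras, with Hermitian conjugation as the involution.

\begin{prop}\label{prop:pos}
Let $f_\pm$ be characters on $E_\pm$, with $f_+$ self-conjugate. Suppose that for each $n$ the functional $f_+\otimes f_-$ on $E_+^{\otimes n}\otimes E_-^{\otimes n}$ is positive, and that there is an MPO $K_n\ge0$ with $(f_+\otimes f_-)(K_n)=\lambda^n$. Then $f_+$ has a real constituent of multiplicity one.
\end{prop}
\begin{proof}
Rescale $K_n$ so that $\lambda=1$. Realize $f_+$ by a map $M$ on a direct sum $V$ of irreducible spaces. By positivity there are signs $\epsilon_n$ such that $\epsilon_nf_+$ and $\epsilon_nf_-$ are positive in length $n$. Put $x_n=(\mathrm{id}\otimes f_-)(K_n)$, so that $\epsilon_nx_n\ge0$.

The contraction $(f_+\otimes f_-)(K_n)$ has a transfer matrix $\mathbb M$ on a space $V\otimes V'$. It preserves each summand of $V$, and $M(x_n)=\Tr_{V'}\mathbb M^n$. By Lemma \ref{lem:rank}, $\mathbb M^n$ is a fixed rank-one idempotent for all large $n$. Hence $y=M(x_n)$ is independent of large $n$, has trace one, and is supported on a single summand $V_0$. An equivalent summand would give a second nonzero eigenvalue, so $V_0$ has multiplicity one. Its conjugate character is also a constituent of $f_+$ and also equals $1$ on the Hermitian element $x_n$. Thus $V_0$ is self-conjugate. Let $\mathcal A$ be the real simple algebra of operators on $V_0$ commuting with $J$.

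Choose $a\ge0$, of some length $k$, with $\Tr(yM(a))\neq0$. This number equals $f_+(x_n\otimes a)$, so it has the sign $\epsilon_n\epsilon_{n+k}$ for every large $n$. Therefore $\epsilon_n$ is eventually periodic, and takes a constant value $\epsilon$ on the positive multiples of some $m$.

Let $\mathcal K\subset\mathcal A$ be the closed convex cone generated by those $M(x)$ which are supported on $V_0$, where $x\geq0$ has length divisible by $m$. It is closed under products. For $a,a'\ge0$ it contains one of $\pm M(a)yM(a')$, so it spans $\mathcal A$. Moreover $\epsilon\Tr\ge0$ on $\mathcal K$. If both $z$ and $-z$ lie in $\mathcal K$, then $\Tr(zz')=0$ for all $z'\in\mathcal K$, and so $z=0$.

Choose a basis $z_i\in\mathcal K$ of $\mathcal A$ and put $t=\sum z_i$. For nonzero $z\in\mathcal K$ the elements $z_izz_j\in\mathcal K$ span $\mathcal A$, so their sum $tzt$ is in the interior of $\mathcal K$. The Perron--Frobenius theorem for cones \cite{BP} says that a linear map which takes the nonzero elements of a closed pointed cone into its interior has exactly one eigenvalue of maximal modulus, counted with multiplicity. The eigenvalues of $z\mapsto tzt$ are the products $t_it_j$ of eigenvalues of $t$. If $J^2=-1$, the $t_i$ come in pairs of equal modulus, and at least four products have maximal modulus. Hence $J^2=1$.
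\end{proof}

\section{Kramers degeneracy of the twisted trace}\label{sec:trace}

Let $Y\cong D^2\times S^1$ be the slice $u=0$ of a ring of $n$ blocks, and let $\Lambda=Y\times[-L,L]$ with $L>3$. The involution $\tau$ rotates $D^2$ by $\pi$. Consider operators on the qubits of $\Lambda$ of the form
\begin{equation}\label{eq:O}
O(x_+,x_-)=O_-(x_-)\otimes\tau\otimes O_+(x_+).
\end{equation}
Here $\tau$ permutes the qubits with $|u|\le2$, and $O_\pm$ are MPOs on the remaining qubits with $\pm u>0$, depending on words $x_\pm\in E_\pm^{\otimes n}$.

\begin{theorem}\label{thm:kramers}
Suppose that $O_+$ is real. Then
\[
\Tr\big(P_\Lambda O(x_+,x_-)\big)=\lambda^nf_+(x_+)f_-(x_-),
\]
where $f_\pm$ are characters, $f_+$ is self-conjugate, and every real constituent of $f_+$ has even multiplicity.
\end{theorem}

We first write the trace as a state sum and cut it at $u=0$, and then identify the state on the cut.

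Subdivide $I=[-1,1]$ into two edges, both directed towards $0$, and let $Q$ be $\Lambda\times I$ with $\partial\Lambda\times I$ collapsed onto $\partial\Lambda$. Over either edge, the flat fields with a given value $F$ at the outer end are the fields $F+\delta\hat g$, where $\hat g$ vanishes at that end and on the collapsed part. Each is obtained $\lambda^n$ times, since the relative cochain complex is acyclic. Summing over them performs the gauge average in $P_\Lambda$. As $P_\Lambda$ is a real symmetric projector,
\begin{equation}
\langle F'|P_\Lambda|F\rangle=\lambda^n\sum_{\hat F}(-1)^{\int_Q\Omega(\hat F)},
\end{equation}
where $\hat F$ ranges over the flat fields on $Q$ with end values $F$ and $F'$.

In the region $|u|\le2$, taking the trace with \eqref{eq:O} glues the two ends by $\tau$. The slice $u=0$ thus becomes a closed 4-manifold $N$. Its cross-section is $D^2\times I$ with $(w,1)\sim(-w,-1)$ and with $I$ collapsed over $\partial D^2$. The map
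\[
(w,t)\longmapsto\pm\big(w,\ \sqrt{1-|w|^2}\,e^{i\pi t/2}\big)\in S^3/\pm1
\]
identifies this cross-section with $\RP^3$, so $N\cong\RP^3\times S^1$. The cubical automorphism $\varrho:t\mapsto-t$ acts on $\RP^3$ as the reflection $\mathrm{diag}(1,1,1,-1)$.

Let $Z_\pm(F;x_\pm)$ be the sum over the half $\pm u\geq0$, including the matrix element of $O_\pm$, with the flat field $F$ fixed on $N$. By \eqref{eq:stokes},
\begin{equation}\label{eq:cov}
Z_\pm(F+\delta g;x)=(-1)^{\Theta_N(F,g)}Z_\pm(F;x).
\end{equation}
If $g=(a,b)$ is closed, then $\Theta_N(F,g)$ is the action of $F+g\cup\mathsf t$ on $N\times S^1$, where $\mathsf t$ generates $H^1(S^1)$. This equals
\[
\int_N\big(aB+Ab+\Sq^2b+\Sq^1(aA)\big)=\int_N(aB+Ab),
\]
because $N$ is parallelizable. By Poincar\'e duality, \eqref{eq:cov} forces $Z_\pm$ to vanish unless $F$ is exact. Define $\Psi(\delta g)=(-1)^{\Theta_N(0,g)}$, and $\Psi=0$ on all other fields. This is well defined by \eqref{eq:cocycle} and the last formula. With $l_\pm(x)=Z_\pm(0;x)$ we have
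\begin{equation}\label{eq:fact}
Z_\pm(F;x)=\Psi(F)\,l_\pm(x).
\end{equation}
The number of exact fields on $N$ is $|C^2(N)|/|H^2(N)|=\lambda^n/4$. Therefore
\begin{equation}\label{eq:quarter}
\Tr\big(P_\Lambda O(x_+,x_-)\big)=\tfrac14\lambda^n\,l_+(x_+)\,l_-(x_-).
\end{equation}

Now take as a basis of letters the flat fields on one block $\RP^3\times[0,1]$ of $N$ which vanish on its two ends. The involution is the antilinear extension of $\varrho$. A word in these basis letters is a flat field on $N$.

\begin{lemma}\label{lem:quat}
On these letters, $2\Psi$ is an irreducible quaternionic character.
\end{lemma}
\begin{proof}
Each basis letter has a relative cohomology class in $H^1(\RP^3)\oplus H^2(\RP^3)=\Z_2^2$, and the class of a word is the sum of the classes of its letters. We have $\Psi(w)\ne0$ exactly when this sum vanishes. In that case $w=\delta g$ with $g$ vanishing at both ends of the word, so appending the zero field does not change $\Psi$. By cyclic invariance, the zero field can be inserted or deleted anywhere. If $w,w'$ have the same length and class, they differ by such a $\delta g$, and then $\Psi(ww'')=\pm\Psi(w'w'')$ with a sign independent of $w''$.

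Consider the algebra of words modulo the kernel of the pairing $\Psi(ww'')$. By the above it has a basis $e_c$, $c\in\Z_2^2$, represented by single letters, with
\[
e_0=1,\qquad e_ce_{c'}=\pm e_{c+c'},\qquad \varrho(e_c)=\pm e_c,\qquad\Psi(e_c)=\delta_{c,0}.
\]
We claim that
\begin{equation}\label{eq:sign}
e_c\,\varrho(e_c)=-1\qquad\text{for }c\ne0 .
\end{equation}
Granting this, let $q_c$ be whichever of $e_c$ and $ie_c$ is fixed by $\varrho$. Then $q_c^2=-1$ for all three nonzero $c$, and $q_cq_{c'}=\pm q_{c+c'}$. So the $q_c$ anticommute, and the fixed algebra of $\varrho$ is the quaternions. The whole algebra is then $M_2(\C)$ with $2\Psi=\Tr$, which proves the lemma.

To prove \eqref{eq:sign}, let $F$ be a letter of class $c=(\alpha,\beta)$. On the ring $N$ of two blocks write $(F,\varrho F)=\delta g$. We must show that $\Theta_N(0,g)=1$. The field $\delta g$ descends to the quotient $N'$ of $N$ by $\varrho$ composed with the translation by one block. Attaching $\RP^3\times D^2$ along $N\to N'$ gives
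\[
\mathcal M=(\RP^3\times S^2)/(\varrho,-1).
\]
This is the projectivization of the sum of the tautological line bundle and $\R^3$ over $\RP^2$. Hence
\[
H^*(\mathcal M)=\Z_2[\mathsf x,\mathsf t]/(\mathsf t^3,\ \mathsf x^4+\mathsf x^3\mathsf t),
\]
the top class is $\mathsf x^3\mathsf t^2$, and restriction to $N'$ has kernel $(\mathsf t^2)$. Pass to singular cubical cochains and extend $g$ over $\RP^3\times D^2$. This extends the field from $N'$ to $\mathcal M$, and by \eqref{eq:stokes} its action on $\mathcal M$ is $\Theta_N(0,g)$. Its class has the form
\[
A=\alpha\,\mathsf x\mathsf t+\alpha'\mathsf t^2,\qquad B=\beta\,\mathsf x^2\mathsf t+\beta'\mathsf x\mathsf t^2 .
\]
We find $AB=\alpha\beta\,\mathsf x^3\mathsf t^2$, $\Sq^2B=\beta\,\mathsf x^4\mathsf t=\beta\,\mathsf x^3\mathsf t^2$ and $A\Sq^1A=\alpha\,\mathsf x^3\mathsf t^2$. The action is $\alpha\beta+\alpha+\beta$, which equals $1$ for every $c\neq0$.
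\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:kramers}]
Each $Z_\pm$ is a periodic local network, hence a character on the letters $F\otimes x$. Its bond variables are the fields on a cut between blocks and the bond index of $O_\pm$. The reflection $\varrho$ preserves the action and exchanges the two indices of the matrix element of $O_+$. Since $O_+$ is real, $\varrho$ combined with complex conjugation provides a $J$ with $J^2=1$. So $Z_+$ is a real character, and so is $l_+$.

Write $l_\pm=\sum_i m_i\chi_i$ with distinct irreducible $\chi_i$. By \eqref{eq:fact},
\[
Z_\pm=\sum_i\frac{m_i}2\,(2\Psi)\otimes\chi_i .
\]
The characters $(2\Psi)\otimes\chi_i$ are irreducible, since single letters $F$ already span $M_2(\C)$. They are distinct, as one sees by putting $F=0$. Hence all $m_i$ are even, and $f_\pm=l_\pm/2$ are characters. If a constituent $\chi_i$ of $l_+$ is real, then $(2\Psi)\otimes\chi_i$ is a quaternionic constituent of $Z_+$, so $m_i/2$ is even. Together with \eqref{eq:quarter} this is the assertion.
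\end{proof}

\section{Nontriviality}\label{sec:main}

We can now prove the main result.

\begin{theorem}\label{thm:main}
There is a constant $\kappa$ with the following property. For any finite-dimensional ancillas on $\Z^4$ and any $\ell\ge1$, no circuit of range $\ell$ conjugates all terms of the $w_2w_3$ Hamiltonian in a cube of side $\kappa\ell$ to diagonal operators.
\end{theorem}

Call a QCA classical if it maps the algebra of diagonal operators onto itself. Shifts of tensor factors and reversible classical cellular automata are of this kind.

\begin{corollary}\label{cor:qca}
Let $\alpha$ be a QCA which takes every term of the $w_2w_3$ Hamiltonian to a diagonal operator, such as the one in Remark \ref{rem:CH}. For no choice of finite-dimensional ancillas is $\alpha\otimes\mathrm{id}$ a composition of finite-depth circuits and classical QCAs.
\end{corollary}
\begin{proof}
Circuits form a normal subgroup of the group of QCAs, so we would have $\alpha\otimes\mathrm{id}=\beta\circ\mathrm{Ad}_C$ with $\beta$ classical and $C$ a circuit. Then $C$ would diagonalize every term.
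\end{proof}

For the rest of the section suppose that a circuit $C$ of range $\ell$ violates the theorem. In Section \ref{sec:walls} we show that the action of $\tau$ near the axis can be terminated by a real MPO at no cost. In Section \ref{sec:proof} we use this to build an operator \eqref{eq:O} to which both Theorem \ref{thm:kramers} and Proposition \ref{prop:pos} apply.

Fix lengths
\[
\ell\ll r_0\ll r_1\ll r_2\ll r_3\ll r_4,\qquad r_0\ll u_0\ll u_1\ll u_2\ll u_3 ,
\]
where each ratio is a large absolute constant. Only two loops will be used, each of size a fixed multiple of $r_4$. So everything takes place over a cube of side $\kappa\ell$.

On a cover of $\{r\le r_4,\ |u|\le u_3\}$, lift every gate of $C$ which lies in this region at distance more than $2\ell$ from the axis. This gives a periodic circuit $\tilde C$ commuting with $h$. \emph{From now on all terms and ground states are conjugated by $\tilde C$.} The terms are then diagonal, except within distance $O(\ell)$ of the axis and of the boundary of the region. Consider a site which is well away from both. The product of the terms near it is diagonal, so by \eqref{eq:ltqo} it forces the site into a definite basis state. We say that the site is \textbf{pinned}. The pinned value is the same on all sheets.

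\subsection{Domain walls on the axis}\label{sec:walls}

Double the cover along its boundary to obtain a closed manifold, and let $\xi$ be the ground state there.

\begin{prop}\label{prop:wall}
After grouping a fixed number of blocks into one, there is an operator $\mathfrak a=\mathfrak a_-\otimes\tau\otimes\mathfrak a_+$ with $\langle\xi|\mathfrak a|\xi\rangle=1$ for all $n$. Here $\mathfrak a_\pm$ are MPOs supported within distance $O(r_0)$ of $\{r=0,\ u=\pm u_0\}$, the MPO $\mathfrak a_+$ is real, and $\tau$ acts on the sites with $r\le r_0$ between them.
\end{prop}

By Proposition \ref{prop:inv}, $\zeta=\xi\otimes\psi'$ has the form $W|0\rangle$, where we have absorbed $\tilde C$ into $W$. Let $H$ be the action of $h$ on the sites with $r\le r_0$ and $|u|\le u_0$, not including the auxiliary qubits. Inside this region $H$ permutes the terms, and near $r=r_0$ it permutes pinned sites. So $H\zeta$ has the same local marginals as $\zeta$ away from the upper and lower \textbf{walls} $\{r\le r_0,\ u=\pm u_0\}$.

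We will need slightly more general rings. If two loops share a long oriented segment, we cut both in the middle of it, identify their sheets there, and form a ring from any cyclic word $\omega$ in the two resulting blocks. A circuit is \textbf{blockwise} if its gates on each block depend only on the type of the block, and agree on the shared segment. The circuit $W$ can be chosen blockwise.

By Lemma \ref{lem:states} there is a blockwise circuit $U$ along the lower wall such that, with $\Gamma=UH$, the state $\Gamma\zeta$ differs from $\zeta$ only along the upper wall. Likewise there are blockwise circuits $D_j$ along the upper wall with $\Gamma^j\zeta\propto D_j\zeta$. Since $H^4=1$, the circuit $\Gamma^4$ is supported along the lower wall. We may therefore take $D_0=D_4=1$, and on the ring $\omega$ we have
\[
\Gamma^4\zeta=\nu(\omega)\zeta,\qquad|\nu(\omega)|=1 .
\]

Pass to the ring $\omega^4$. Let $S$ be the translation by one copy of $\omega$, so that $S\zeta=\zeta$, and put $T=S\Gamma$. Apply the gates of $D_j$ to $\zeta$ on the $j$-th copy, for $j=0,1,2,3$. The resulting state and its image under $T$ differ only at the four \textbf{junctions}, where the copies meet on the upper wall. By Lemma \ref{lem:states} we can modify junctions $1,2,3$ by local unitaries so that each is the image under $T$ of the previous one. Junction $3$ is then mapped to junction $0$, because $T^4=\Gamma^4$ acts only along the lower wall. We obtain an eigenvector $\eta=R\zeta$ of $T$, where $R$ is a circuit along the upper wall. Define
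\begin{equation}
\mu(\omega)=\langle\eta|T|\eta\rangle/\nu(\omega).
\end{equation}

\begin{lemma}\label{lem:indep}
The phase $\mu(\omega)$ does not depend on the choices made, nor on the position of the junction in the cyclic word $\omega$.
\end{lemma}
\begin{proof}
Suppose that $\eta'$ is another choice, with the junctions in the same or nearby positions. Let $v$ be a local unitary turning junction $0$ of $\eta$ into that of $\eta'$. Then $\eta'\propto\prod_{j=0}^3T^jvT^{-j}\,\eta$. The four factors have disjoint supports, and $T^4$ commutes with $v$. So their product commutes with $T$, and the eigenvalues agree. The junction can be moved anywhere by such steps.

Another choice of $U$ multiplies $\Gamma$ by a blockwise circuit along the lower wall which has $\zeta$ as an eigenvector. If its eigenvalue on $\omega$ is $q$, then on $\omega^4$ it is $q^4$, by Lemma \ref{lem:rank}. Both $\langle\eta|T|\eta\rangle$ and $\nu(\omega)$ are multiplied by $q^4$. Finally, stacking $\zeta$ with another state prepared by a blockwise circuit does not change $\mu$. Two choices $\psi',\psi''$ can thus be compared on $\xi\otimes\psi'\otimes\psi''\otimes\xi$.
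\end{proof}

\begin{lemma}\label{lem:turn}
If $\gamma$ is a square, then $\mu(\gamma^{2m})^2=1$ for all large $m$.
\end{lemma}
\begin{proof}
Let $\gamma$ and $\gamma'$ be any two loops sharing a segment. On the ring $\omega$ we have
\[
\nu(\omega)=\prod_{j=0}^3\langle0|W^\dagger D_{j+1}^\dagger\Gamma D_jW|0\rangle .
\]
This is a blockwise network, with transfer matrices $M$ for $\gamma$ and $M'$ for $\gamma'$. By Lemma \ref{lem:rank}, $M^k=t^k\pi$ for large $k$, where $\pi$ is a rank-one idempotent and $t\neq0$.

Regard $\omega^4$ as four layers over $\omega$. Then $\langle\eta|T|\eta\rangle$ is the same network, modified only near the junction. If the junction lies between two blocks $\gamma$, their contribution $M^2$ is replaced by some matrix $\mathbb J$. Since $\pi$ has rank one,
\[
\mu(\gamma^m\gamma'^{2m}\gamma^m)
=\frac{\Tr(\mathbb J\,\pi M'^{2m}\pi)}{t^2\Tr(\pi M'^{2m})}
=\frac{\Tr(\mathbb J\pi)}{t^2}=\mu(\gamma^{2m}).
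\]
Moving the junction to the middle of $\gamma'^{2m}$ shows in the same way that this equals $\mu(\gamma'^{2m})$.

Now let $\gamma$ be a square and $\bar\gamma$ its reverse. Choose a non-planar loop $\gamma'$ which follows one side of $\gamma$ in the same direction and the opposite side in the reverse direction. It shares an oriented segment with each of $\gamma$ and $\bar\gamma$, so $\mu(\gamma^{2m})=\mu(\bar\gamma^{2m})$. On the other hand, reversing the loop inverts both $h$ and $S$. For $\bar\gamma$ we may therefore use $\Gamma^{-1}$, $T^{-1}$ and the same vector $\eta$. This gives $\mu(\bar\gamma^{2m})=\mu(\gamma^{2m})^{-1}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:wall}]
Let $\gamma$ be a square. Choose the phase of $U$ so that $\nu(\gamma)=1$. Then $\nu(\gamma^n)=1$ for all $n$, by Lemma \ref{lem:rank}. Let $\Sigma$ be a neighbourhood of the upper wall containing the supports of the $D_j$ and of $R$, and write $\Gamma^2=\tau_\Sigma\otimes\Gamma'$. Taking as letters the operators on one block of $\Sigma$, define the character
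\[
\varphi(y)=\langle\zeta|y\otimes\Gamma'|\zeta\rangle .
\]
It is self-conjugate, because $\Gamma'^2=\Gamma^4$ fixes $\zeta$. Realize it by a map $M$ on a direct sum $V$ of irreducible spaces, with an invertible antilinear $J$ such that $JM(y)=M(y^\dagger)J$.

We have $|\varphi(D_2^\dagger\tau_\Sigma)|=1$ for every $n$. By Lemma \ref{lem:rank}, the large powers of the corresponding transfer matrix have rank one. They are supported on one summand $V_0$, which has multiplicity one. We show that $V_0$ is real.

Take $\omega=\gamma^{2m}$ with $m$ large. By Lemma \ref{lem:turn}, $T^2\eta=\eta$ on $\omega^4$. With $R'=S^{-2}RS^2$ this gives
\begin{equation}\label{eq:one}
\varphi(R'^\dagger\tau_\Sigma R)=1 .
\end{equation}
The translation $S^2$ exchanges $R$ and $R'$. So the tensor network of $R'^\dagger\tau_\Sigma R$ on the second half of the ring is the adjoint of the one on the first half. Hence \eqref{eq:one} reads $\Tr(\mathbb M\mathcal J\mathbb M\mathcal J^{-1})=1$. Here $\mathbb M$ is the transfer matrix of the first half, and $\mathcal J$ is $J$ times the complex conjugation exchanging the bond spaces at its two ends.

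In the middle of copy $0$ we have $R=1$ and $R'=D_2$. So $\mathbb M$ contains a high power of the transfer matrix considered above, and $\mathbb M=v\otimes v'$ for a vector $v$ and a covector $v'$ supported on $V_0$. Since the trace is nonzero, $J$ preserves $V_0$. Normalizing $J^2=\pm1$ on $V_0$, we get
\[
1=v'(\mathcal Jv)\,\overline{v'(\mathcal J^{-1}v)}=J^2\,|v'(\mathcal Jv)|^2 .
\]
Thus $J^2=1$.

For large $n$ the operators $M(D_2^\dagger\tau_\Sigma)$ are nonzero multiples of one operator supported on $V_0$. Multiplying on both sides by other words, we see that for a sufficiently large fixed $k$, every operator supported on $V_0$ equals $M(y)$ with $y$ of length $k$. Choose $y$ so that $M(y)$ is a rank-one idempotent commuting with $J$, and replace $y$ by its Hermitian part. Then $\varphi(y^{\otimes n})=1$ for all $n$.

Group $k$ blocks into one and put $\mathfrak a=\langle\psi'|y^{\otimes n}\otimes\Gamma'|\psi'\rangle$. The state $\psi'$ has no correlations between the two walls, so $\mathfrak a$ factorizes as stated. The reduced density matrix of $\psi'$ on $\Sigma$ is a partial trace of $W|0\rangle\langle0|W^\dagger$, hence a real MPO. Since $y$ is Hermitian, $\mathfrak a_+$ is real.
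\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}\label{sec:proof}

We use the square loop and the blocks of Proposition \ref{prop:wall}, and return to the cover before doubling. Let $\Lambda\subset\Lambda'$ be the regions $\{r\le r_3,\ |u|\le u_1\}$ and $\{r\le r_3,\ |u|\le u_2\}$. Let $P$ and $P'$ be the products of their terms, including the ancilla terms, and write $P'=PQ'$, where $Q'$ is the product of the additional terms.

All terms of $P$ are supported in a slab $|u|\le u_1+O(\ell)$. Divide the slab into the \textbf{core} $r<r_1$, the \textbf{buffer} $r_1\le r\le r_2$ and the \textbf{shell} $r>r_2$. Its two \textbf{ends} are the parts with $\pm u\ge u_1-O(\ell)$. We take them thick enough that $Q'$ meets the slab only in the ends, and that $P$ pins the buffer outside the ends. Let $\Pi$ be the projector onto the pinned configuration of the whole buffer. Every term meeting the buffer or the shell is diagonal, and no term meets both the core and the shell. Therefore
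\begin{equation}
P\Pi=P_{\rm core}\otimes\Pi\otimes P_{\rm shell},
\end{equation}
with $P_{\rm shell}$ diagonal. The same construction on the two-fold cover gives a projector $P^{(2)}_{\rm shell}$. A configuration of the two-fold shell satisfies it exactly when its $\tau$-invariant lift satisfies $P_{\rm shell}$. Let $\iota$ be the isometry which performs this lift on the ends of the shell.

Let $E_\pm$ be the tensor product of two matrix algebras: that of one block of the $\pm$ end of the four-fold core, and that of one block of the $\pm$ end of the two-fold shell. For a word written as $x_+\otimes x_-=x_{\rm core}\otimes x_{\rm shell}$, let $\mathcal O(x_+,x_-)$ be the tensor product of
\begin{enumerate}[i)]
\item the operator $\mathfrak a$ of Proposition \ref{prop:wall};
\item $\tau$ on the remaining sites of the core and buffer with $|u|\le u_0/2$, and on the shell outside its ends;
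\item $x_{\rm core}$ on the ends of the core, the pinning projector on the ends of the buffer, and $\iota x_{\rm shell}\iota^\dagger$ on the ends of the shell;
\end{enumerate}
with the identity on all other sites.

We compute $\Tr(P\mathcal O)$. The sites of the core and buffer in ii) are pinned by $P$, so $\tau$ acts trivially on them. By \eqref{eq:ltqo} and Proposition \ref{prop:wall}, $\mathfrak a$ can be replaced by $1$. On the shell only $\tau$-invariant configurations contribute, because $P_{\rm shell}$ is diagonal. Thus
\begin{equation}\label{eq:positive}
\Tr\big(P\mathcal O(x_+,x_-)\big)=\lambda^n\,\Tr(P_{\rm core}\,x_{\rm core})\,\Tr(P^{(2)}_{\rm shell}\,x_{\rm shell}).
\end{equation}
This is a positive functional on $E_+^{\otimes n}\otimes E_-^{\otimes n}$.

Next we find a positive MPO on which it equals $\lambda^n$. By Lemma \ref{lem:dim}, $\Tr P'=\lambda^n$ on both covers. Since $P'$ pins the buffer of the slab,
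\[
P'=(P_{\rm core}\otimes\Pi\otimes P_{\rm shell})\,Q' .
\]
On the four-fold cover, let $K_{\rm core}$ be the trace of $\Pi P_{\rm shell}Q'$ over all sites outside the core. On the two-fold cover, let $K_{\rm shell}$ be the trace of $P^{(2)}_{\rm core}\Pi Q'$ over all sites outside the shell. Each is a partial trace of a product of commuting local projectors, hence a positive MPO, and each acts only on the ends. By construction
\[
\Tr(P_{\rm core}K_{\rm core})=\lambda^n,\qquad\Tr(P^{(2)}_{\rm shell}K_{\rm shell})=\lambda^n .
\]
So \eqref{eq:positive} takes the value $\lambda^n$ on $K_{\rm core}\otimes K_{\rm shell}$.

Finally, undo the conjugation by $\tilde C$. The operator $\mathcal O$ equals $\tau$ on all sites with $|u|\le u_0/2$, and the lifted gates commute with $\tau$. So $\tilde C^\dagger\mathcal O\tilde C$ equals $\tau$ on $|u|\le2$, times an MPO on each side. The MPO on the side $u>0$ is real, since $\mathfrak a_+$ is. Multiply by the ancilla terms of $P$ and trace out all sites other than the qubits of $\Lambda$. This preserves reality, and the sites with $|u|\le2$ contribute a factor $\lambda^n$. We are left with a trace of the form considered in Theorem \ref{thm:kramers}.

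Hence \eqref{eq:positive} equals $\lambda^nf_+(x_+)f_-(x_-)$, where every real constituent of $f_+$ has even multiplicity. But we have verified the hypotheses of Proposition \ref{prop:pos}, which gives a real constituent of multiplicity one. This contradiction proves Theorem \ref{thm:main}. \qed

\appendix

\section{Invertibility on closed manifolds}\label{app:inv}

We prove Proposition \ref{prop:inv}. For related models on the cubic lattice, disentangling circuits for two copies appear in \cite{FHH21,ChenHsin}. The argument below applies also near the branch locus. The ancillas are already in the state $|0\rangle$ and can be ignored.

Take two copies of the model, with fields $F$ and $F+G$. Passing to the variables $F=(A,B)$ and $G=(A',B')$ is an on-site change of basis. Put $F\cdot G=A\cup B'+B\cup A'$. In cohomology,
\[
\Omega(F)+\Omega(F+G)=\Omega(G)+F\cdot G+\Sq^1(AA').
\]
This holds in particular on the universal cubical set of flat pairs, and the image of $\Sq^1$ vanishes with $U(1)$ coefficients. So the cocycles $(-1)^{\Omega(F)+\Omega(F+G)}$ and $(-1)^{\Omega(G)+F\cdot G}$ differ by the coboundary of a natural $U(1)$-valued 4-cochain. Set this cochain to $1$ on non-flat cubes. Its integral over the oriented manifold $X$ is a diagonal circuit, which conjugates the terms of the first action into those of the second.

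Apply Hadamard gates to $F$, so that the basis is labelled by $v=(c,G)$ with $c\in C_2\oplus C_3$. Define a map $D$ from cochains to chains by $\langle F,Dg\rangle=\int F\cdot g$, and similarly in all other degrees. Its mapping cone has the differential $d(c,G)=(\partial c+DG,\ \delta G)$. The terms are now locally equivalent to two conditions. The first is $dv=0$. The second is invariance under
\begin{equation}\label{eq:move}
|v\rangle\longmapsto(-1)^{\Theta(G,g)}|v+dw\rangle,\qquad w=(e,g).
\end{equation}

The map $D$ is the cap product with the fundamental cycle. By Poincar\'e--Lefschetz duality for a neighbourhood of its support, every cycle of the cone with bounded support is the boundary of a chain with bounded support. Choosing such chains for basis elements, one degree at a time, gives a linear map $s$ of bounded range with $ds+sd=1$.

Let $g(v)$ be the second component of $sv$. Where $v$ is a cycle we have $G=\delta g(v)$. Since $sdw=w+dsw$, the parameter $g(dw)$ differs from $g$ by a local coboundary. By \eqref{eq:cocycle}, the diagonal circuit $(-1)^{\Theta(0,g(v))}$ therefore removes the signs in \eqref{eq:move}. After this the unique ground state is the uniform superposition of all cycles. In particular a single copy has a unique ground state $\psi$.

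The cycles form the image of the idempotent $p=ds$. Put $q=sd=1+p$, and add a register $v'$ in the uniform superposition over the image of $q$. Over $\Z_2$,
\[
\begin{pmatrix}p&q\\q&p\end{pmatrix}
=\begin{pmatrix}1&q\\0&1\end{pmatrix}\begin{pmatrix}1&0\\q&1\end{pmatrix}\begin{pmatrix}1&q\\0&1\end{pmatrix}.
\]
So this involution of $(v,v')$ is a circuit of CNOT gates. It takes the state to $|+\rangle$ on the first register and $|0\rangle$ on the second. At each site this conclusion uses only the terms nearby. Indeed, the second output is $sdv+pv'$, which vanishes wherever $v$ is locally a cycle, and flipping a bit $b$ of the first output corresponds to adding $(dsb,qb)$ to the input. We take $\psi'$ to be the second copy of $\psi$ together with the added register, and finish with Hadamard gates. \qed

\section{States prepared by circuits}

We record two standard facts in the form used in Section \ref{sec:walls}. The sheets over a site are treated as one site, so that $H$ is on-site. A circuit state is a state obtained from a product state by a circuit, and distances are measured against the ranges of the circuits involved.

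\begin{lemma}\label{lem:states}
Suppose that two circuit states have the same local marginals away from some well-separated regions.
\begin{enumerate}[i)]
\item They differ by a product of unitaries, one supported near each region. If there are no such regions, they are proportional.
\item If both circuits are blockwise and a region is a wall, then the unitary for that region can be taken to be a blockwise circuit along the wall, up to an overall phase.
\end{enumerate}
\end{lemma}
\begin{proof}
Undo the circuit of the first state. The second becomes a circuit state which equals $|0\rangle$ away from the regions. It has no correlations between different regions, so it is a product of pure states, one near each region. This proves i).

For ii), unwrap the ring to a line and choose widely spaced intervals on the wall, each a few times longer than the range of correlations. The two sides of such an interval are uncorrelated. The rank of the reduced state of each side is at most the dimension of the adjacent half of the interval. By the uniqueness of purifications, a unitary on the interval disconnects the state at its midpoint. A second layer of gates takes the resulting pieces to $|0\rangle$. Purity of a piece is a condition on local marginals, so the gates can be chosen blockwise. The circuit then descends to every ring, where it has the same effect on local marginals.
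\end{proof}

\end{document}
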